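\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newenvironment{proof}{\par\medskip\noindent{\bf Proof\ }}
  {\unskip\hfill$\Box$\par\bigskip}

\title{Laws of symmetric groups -- templates and a superlinear lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem of whether the symmetric groups $S_n$ satisfy laws of length linear in $n$
is settled in the negative. Every law of $S_n$, in any number of variables, has length
at least $c\,(n/\log n)^{11/9}$. Equivalently, each nontrivial element of length $L$
in a free group lies outside some subgroup of index $O(L^{9/11}\log L)$. The previous
bound, due to Buskin [Economical separability in free groups, Siberian Math.~J. (2009)],
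was $L/2+2$. The proof cuts a word into pieces and sends all of them through one small
template, each along its own diagonal. The true length of the shortest law is still unknown.
\end{abstract}

\section{Introduction}

A \emph{letter} is a variable $x$ or its formal inverse $x^{-1}$, and a \emph{word} is a
finite sequence of letters. A word is \emph{reduced} if no letter in it is followed by its
inverse. A nonempty reduced word is a \emph{law} of a group $G$ if every substitution of
elements of $G$ for the variables turns it into the identity. We write $\alpha(n)$ for the
length of a shortest law of the symmetric group $S_n$, with no restriction on the number
of variables.

A word fails to be a law of $S_n$ exactly when, as an element of a free group, it lies
outside some subgroup of index at most $n$. Lower bounds on $\alpha(n)$ are therefore
upper bounds on the \emph{divisibility function} $D(L)$, the least $n$ such that each
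nontrivial element of length at most $L$ lies outside a subgroup of index at most $n$.
This function is a basic measure of the residual finiteness of free groups \cite{BM}.

We work with digraphs whose arcs are labelled by variables; loops and parallel arcs are
allowed. Following the usual terminology for Stallings graphs \cite{Stallings}, such a
digraph is \emph{folded} if at most one arc of each label leaves, and at most one enters,
each vertex. We then write $y\cdot x$ for the head of the $x$-arc leaving $y$, and
$y\cdot x^{-1}$ for the tail of the $x$-arc entering $y$. This notation extends to words,
wherever it is defined. A pair $(y,s)$ of a vertex and a letter is a \emph{slot}, and it
is \emph{free} if $y\cdot s$ is undefined. The \emph{degree} of $y$ is the number of its
slots that are not free. Walks and paths may use arcs in either direction, and the
\emph{label} of a walk is the word that it spells. A walk is \emph{non-backtracking} if its
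label is reduced.

A folded digraph \emph{separates} $w$ if $y\cdot w$ is defined and different from $y$ for
some vertex $y$. Partial injections of a finite set extend to permutations, so a word
separated by a folded digraph with at most $n$ vertices is not a law of $S_n$.
To make such digraphs smaller we use \emph{congruences}. These are the equivalence
relations on the vertices in which $y\sim z$ implies $y\cdot s\sim z\cdot s$ whenever both
are defined. The quotient by a congruence is again folded.

Two bounds are immediate. A reduced word is separated by the path that it labels, so
$\alpha(n)\ge n$; and $x^{\mathrm{lcm}(1,\dots,n)}$ is a law of exponential length.
Bogopolski asked whether, for a fixed number of variables, $D(L)=O(\log L)$
\cite[Problem 15.35]{Kourovka}. Bou-Rabee and McReynolds \cite{BM} and Gimadeev and
Vyalyi \cite{GV} showed that this is false. Kozma and Thom \cite{KT} then found laws of
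$S_n$ of length $\exp(O((\log n)^4\log\log n))$.

The lower bound has moved much less. Buskin \cite{Buskin} proved that $D(L)\le L/2+2$,
that is, $\alpha(n)\ge 2n-O(1)$, and to our knowledge this is the best bound obtained so
far. More is known for special words. For instance, Robson \cite{Robson} separated
$uv^{-1}$ on $O(\sqrt L)$ points when $u$ and $v$ are distinct words of the same length
that contain no inverses. It is also conjectured that a random pair of elements of $S_n$
satisfies no relation shorter than $c\,n\log n$, but Eberhard's bound in this direction
is of order $n^{1/3}$; see \cite{GHSSV,Eberhard}. This leaves the following question
(see \cite{KT} for background).

\begin{question}\label{q:linear}
Does $\alpha(n)/n$ tend to infinity? Equivalently, is $D(L)=o(L)$?
\end{question}

In Section~\ref{sec:main} we show that the answer is yes, by a power of $n$:
$$
  \alpha(n)\ge c\,(n/\log n)^{11/9}
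  \qquad\hbox{and}\qquad
  D(L)=O(L^{9/11}\log L).
$$
This is more than any girth estimate could give, since a Cayley graph of $S_n$ of degree
at least three has girth $O(n\log n)$.

\bigskip

Our argument resembles the template construction of DeVos, Mohar, and \v{S}\'amal
\cite[Construction 3]{DMS} for highly arc-transitive digraphs. A long walk in their
digraph consists of many short walks through a single finite template, started at
successive times. Each short walk occupies one diagonal of the array of coordinates, and
the diagonals can be adjusted one after another without disturbing each other. We work
in the opposite direction. We begin with one long walk, labelled by a putative
law, and cut it into pieces. All pieces are sent through the same small template, with
diagonals assigned to them one after another. Even two equal pieces can be kept apart,
by letting them enter the template at different moments. No theorem of \cite{DMS} is
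needed.

In Section~\ref{sec:templates} we find a template that offers many diagonals to each
piece. It is random, and we study it by exposing a walk step by step, as in Broder and
Shamir \cite{BS}. The usual form of that argument handles walks of length up to about
$\sqrt n$ on $n$ vertices; we extend it to about $n^{2/3}$.

Outside the template, two diagonals are told apart by the letters that precede and follow
them. This fails where the word is periodic. In Section~\ref{sec:periodic} we deal with
the periodic stretches by winding them around short cycles. Finally, in
Section~\ref{sec:main} the pieces are glued to the template. All implied constants are
absolute, and we use only the finitely many variables that occur in the words considered.


\section{Templates with many diagonals}
\label{sec:templates}

Let $Y$ be a finite folded digraph, the \emph{template}, and let $v=s_1\cdots s_\ell$ be
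a reduced word. Unroll $Y$ along $v$: take the levels $V(Y)\times\{t\}$ for
$0\le t\le\ell$, and join $(y,t-1)$ to $(y\cdot s_t,t)$ whenever $y\cdot s_t$ is defined.
As $Y$ is folded, the result is a disjoint union of directed paths, which we call the
\emph{diagonals} of $v$.

Suppose that $\ell\ge 2p$ for a positive integer $p$, and consider a diagonal that starts
at $(y,i)$ and ends at $(y',j-1)$, where
$$
  1\le i\le p \qquad\hbox{and}\qquad \ell-p<j\le\ell .
$$
The slots $(y,s_i^{-1})$ and $(y',s_j)$ are then free. If they are different, we call the
diagonal a \emph{$p$-passage} of $v$. Note that a passage is determined by $(y,i)$, and
also by $(y',j)$.

\paragraph{Construction 1}
Let $r\ge2$ and $n\ge 2r$ be integers. For each variable choose a permutation of
$\{1,\dots,n\}$, uniformly and independently. These permutations define a folded digraph
$X$ with no free slots. Delete each arc of $X$ independently with probability $1/r$, and
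let $Y$ be the resulting template.

\bigskip

We first show that a given step of a walk in $X$ is unlikely to share its arc with any
other step.

\begin{lemma}\label{lem:walk}
Let $v=s_1\cdots s_\ell$ be a reduced word with $\ell\le r$. Let $y_0$ be a uniformly
random vertex, independent of $X$, and let $e_1,\dots,e_\ell$ be the arcs used by the walk
in $X$ that starts at $y_0$ and has label $v$. Then, for every $t$, the probability that
$e_t=e_u$ for some $u\ne t$ is $O(r^{3/2}/n)$.
\end{lemma}

\begin{proof}
Write $y_t=y_0\cdot s_1\cdots s_t$. For fixed $X$ the map $y_0\mapsto y_t$ is a bijection,
so $y_t$ is uniform and independent of $X$. Hence every segment of the walk, taken in
either direction, is itself a walk of the kind described in the lemma. By reversing the
walk, it is enough to treat $u<t$.

Let $G_t$ be the subdigraph formed by $y_0,\dots,y_t$ and $e_1,\dots,e_t$. Step $t$ is
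\emph{new} if $e_t$ is not in $G_{t-1}$, and \emph{old} otherwise. Whether step $t$ is new
is decided by the first $t-1$ steps. If it is new, then given these steps, $y_t$ is
uniform among the vertices $y$ for which $y\cdot s_t^{-1}$ is undefined in $G_{t-1}$.
There are at least $n-r\ge n/2$ of these, so each has probability at most $2/n$.

Put $q=\lceil\sqrt r\,\rceil$, and let $A$ be the event that $y_u=y_{u'}$ for some $u,u'$
with $0<u'-u\le q+1$. As long as a walk with reduced label has not repeated a vertex, its
next step is new. Thus a segment with $k$ steps repeats a vertex with probability at most
$\sum_{i\le k}2i/n=k(k+1)/n$. Any two times at distance at most $q+1$ lie in a common
segment that starts at a multiple of $q+1$ and has at most $2q+2$ steps. Consequently
$$
  \Pr[A]=O\Bigl(\frac rq\cdot\frac{q^2}{n}\Bigr)=O(r^{3/2}/n).
$$
If $A$ fails, then $e_u\ne e_{u'}$ whenever $0<u'-u\le q$.

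Next, fix $k\le\ell$. Let $B_k$ be the event that for some $u<k$, step $u$ is new and all
of $e_{u+1},\dots,e_k$ belong to $G_{u-1}$. We claim that
\begin{equation}\label{eq:B}
  \Pr[B_k]\le 2(r+1)/n .
\end{equation}
For $u<k$, call a vertex $z$ of $G_{u-1}$ \emph{critical at $u$} if
$z\cdot s_k^{-1}\cdots s_{u+1}^{-1}$ is defined in $G_{u-1}$, but
$z\cdot s_k^{-1}\cdots s_{u}^{-1}$ is not. The first of these two vertices is the
\emph{target} of $z$. Suppose that $z$ is critical at $u$ and that $u<u'<k$. Then
$z\cdot s_k^{-1}\cdots s_{u'}^{-1}$ is defined in $G_{u-1}\subseteq G_{u'-1}$, so $z$ is not
critical at $u'$. Every vertex is therefore critical at most once. If $c_u$ denotes the
number of vertices critical at $u$, then $\sum_u c_u\le |V(G_\ell)|\le r+1$.

If $B_k$ holds because of step $u$, then $y_k$ is critical at $u$ and its target is $y_u$.
The critical vertices and their targets are determined by the first $u-1$ steps. Given
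those steps, the probability that step $u$ is new and lands on a target is at most
$2c_u/n$. Taking expectations and summing over $u$ proves (\ref{eq:B}).

Finally, suppose that step $t$ is old and that $A$ fails. Step~1 is new, so there is a
last new step $u<t$. The arcs $e_{u+1},\dots,e_t$ lie in $G_u$, and the first $q$ of them
(or all, if there are fewer) differ from $e_u$. If $t-u\le q$, then $B_t$ holds. Otherwise
$B_k$ holds for the multiple $k$ of $q$ with $u<k\le u+q$. So step $t$ is old with
probability at most
$$
  \Pr[A]+\Bigl(\frac rq+1\Bigr)\frac{2(r+1)}{n}=O(r^{3/2}/n),
$$
as required.
\end{proof}

\begin{theorem}\label{thm:template}
There is a constant $C_0\ge2$ with the following property. Let $m,n,p,r$ be positive
integers with $n\ge C_0r^{3/2}$ and $np\ge r^2$. Given at most $m$ reduced words of lengths
between $2p$ and $r$, there is a template with $O(n\log(2m))$ vertices in which each of
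these words has at least $np^2/(16r^2)$ $p$-passages.
\end{theorem}

\begin{proof}
Put $\mu=np^2/r^2$. Fix one of the words, of length $\ell$, and take $X$ and $Y$ from
Construction~1. Consider the $np^2$ triples $(y,i,j)$ with $y\in V(X)$, $1\le i\le p$ and
$\ell-p<j\le\ell$. The \emph{marked arcs} of such a triple are the $i$-th and the $j$-th
arc of the walk in $X$ that spells our word from $y$. The triple is \emph{eligible} if the
walk uses each marked arc only once; in particular, the two marked arcs then differ. By
Lemma~\ref{lem:walk}, if $C_0$ is large enough, the expected number of eligible triples is
at least $np^2/2$.

An eligible triple \emph{succeeds} if its marked arcs are deleted and all other arcs of
its walk are kept. The part of the walk between the marked arcs is then a $p$-passage, and
different triples give different passages. Let $Z$ be the number of successful triples.
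Given $X$, an eligible triple succeeds with probability at least
$r^{-2}(1-1/r)^r\ge r^{-2}/4$. Hence $\mathbb{E}Z\ge\mu/8$.

To bound the second moment, fix $X$. An arc and the step at which it is used determine the
starting vertex of the walk. So each arc is marked in at most $2p^2$ triples. Also, a given
pair of arcs is marked in at most $2p$ eligible triples: we choose which arc is used at
step $i$ and the value of $i$, and these determine $y$ and $j$. Two eligible triples can
both succeed only if all their marked arcs are deleted. Sorting the ordered pairs of
triples by whether they share no, one, or two marked arcs, we get
$$
  \mathbb{E}Z^2\le \frac{(np^2)^2}{r^4}+\frac{np^2\cdot4p^2}{r^3}+\frac{np^2\cdot 2p}{r^2}
  =\mu^2+\frac{4p^2}{r}\,\mu+2p\mu\le7\mu^2 .
$$
The last inequality uses $n\ge r$ and $np\ge r^2$. By the Paley--Zygmund inequality,
$$
  \Pr[Z\ge\mu/16]\ge\frac{(\mathbb{E}Z)^2}{4\,\mathbb{E}Z^2}\ge\frac1{1792}.
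$$

Now take the disjoint union of $\lceil1792\ln(2m)\rceil$ independent copies of $Y$.
A given word has fewer than $\mu/16$ passages in it with probability at most $1/(2m)$.
So some outcome works for all the words.
\end{proof}


\section{Periodic stretches}
\label{sec:periodic}

Throughout this section, $w$ is a reduced word of length $L$, and $p$ and $r$ are positive
integers with $200p\le r\le L$. We put $m=\lfloor4L/r\rfloor$. Our aim is a digraph that
separates $w$ and consists mostly of at most $m$ paths, none of which ends in a periodic
environment.

Let $T$ be the Cayley tree of the free group, viewed as a folded digraph, and let
$W=z_0z_1\cdots z_L$ be a path in $T$ with label $w$. A word $s_1\cdots s_k$ is
\emph{periodic} if there is a $q$ with $1\le q\le p$ such that $s_t=s_{t+q}$ for all
$1\le t\le k-q$. A walk is periodic if its label is. Subpaths and reverses of periodic
paths are periodic. An \emph{axis} is a two-way-infinite path in $T$ whose label has a
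period $q\le p$.

We use the theorem of Fine and Wilf \cite{FW} in the following form: two
two-way-infinite sequences with periods $q$ and $q'$ that agree in $q+q'$ consecutive
positions are equal.

\begin{lemma}\label{lem:axis}
The following hold for paths in $T$.
\begin{enumerate}[label=(\roman*)]
\item A periodic path of length at least $2p$ lies on exactly one axis.
\item A path of length at least $3p$ that is not periodic has a subpath of length $3p$
that is not periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), extend the label periodically in both directions. The extension is reduced,
because every pair of consecutive letters in it already occurs in the original label.
This gives an axis, which is unique by the theorem of Fine and Wilf.

For (ii), suppose that all subpaths of length $3p$ are periodic. Consecutive ones share at
least $2p$ arcs, so by (i) they lie on the same axis. This axis contains the whole path.
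\end{proof}

A periodic stretch is separated by a cycle of suitable length. The next lemma is a variant
of the familiar choice of a small modulus that does not divide a given number.

\begin{lemma}\label{lem:modulus}
If $1\le q\le p$ and $20p\le k\le L$, then there is a multiple $Q$ of $q$ with
$20p<Q=O(p\log L)$ such that $k$ differs by at least $10p$ from every multiple of $Q$.
\end{lemma}

\begin{proof}
Let $q'$ be a multiple of $q$ with $p\le q'<2p$, and let $h=\lfloor k/q'\rfloor\ge10$.
The product of the twenty integers $h-9,\dots,h+10$ is positive and at most $(L+10)^{20}$.
By Chebyshev's estimate for the product of primes, some prime $\pi=O(\log L)$ does not
divide it. Necessarily $\pi>20$. Put $Q=\pi q'$. Every multiple of $Q$ is at most
$(h-10)q'$ or at least $(h+11)q'$, and the claim follows.
\end{proof}

\paragraph{Construction 2}
Let $\rho=\lfloor r/2\rfloor$. The \emph{probes} are the subpaths of $W$ of length $60p$
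that start at $z_0,z_\rho,z_{2\rho},\dots$, as far as they fit in $W$. They are pairwise
disjoint, and there are at most $m$ of them. Each probe gives a subpath of $W$, called a
\emph{site}, in one of two ways.
\begin{enumerate}[label=(\alph*)]
\item If the probe contains a periodic subpath of length $20p$, pick one and let $A$ be
its axis. We say that $A$ is \emph{chosen}. The site is $A\cap W$.
\item Otherwise, by Lemma~\ref{lem:axis}(ii), the first third and the last third of the
probe each contain a subpath of length $3p$ that is not periodic. Pick one in each. The
site is the shortest subpath of $W$ containing both, and we call it \emph{plain}.
\end{enumerate}
Different probes may give the same axis, and hence the same site.

Let $T'$ be the union of $W$ and the chosen axes. For each chosen axis $A$, take $Q$ from
Lemma~\ref{lem:modulus}, where $q\le p$ is a period of $A$ and $k$ is the length of
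$A\cap W$. Identify all vertices of $A$ whose distance is a multiple of $Q$. Let $\Gamma$
be the resulting quotient of $T'$. We keep the names $z_0$ and $z_L$ for their images.

Finally, delete from $W$ the vertices of all sites. The components that have length at
least $2p$ and contain neither $z_0$ nor $z_L$ are the \emph{links}. Let $a$ be an end of a
link, and let $b$ be its neighbour in $W$ outside the link. The \emph{collar} at $a$
consists of the vertices of $\Gamma$ reached by non-backtracking walks of length between
$1$ and $4p+1$ that begin with the step from $a$ to $b$.

\begin{proposition}\label{prop:skeleton}
The digraph $\Gamma$ is finite and folded, and $z_0\cdot w=z_L\ne z_0$ in $\Gamma$.
Moreover:
\begin{enumerate}[label=(\roman*)]
\item There are at most $m$ links. They are disjoint paths in $\Gamma$, of lengths between
$2p$ and $r$, and their vertices have degree two. Only $O(mp\log L+r)$ vertices of $\Gamma$
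are not on links.
\item The collar at $a$ induces a path that either starts at $b$ or is centred at $b$. Its
vertices other than $b$ have degree two in $\Gamma$.
\item The collars are disjoint from each other and from the links, and they contain
neither $z_0$ nor $z_L$.
\item No non-backtracking walk of length $3p+1$ that begins with the step from $a$ to $b$
is periodic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be a chosen axis with site $S$, and suppose that another chosen axis $A'$, with
site $S'$, meets $A$. Three pairwise intersecting subtrees of a tree have a common vertex,
so $S$ meets $S'$. By Lemma~\ref{lem:axis}(i), the path $A\cap A'$ has length less than
$2p$. As $S'$ has length at least $20p$, it is not contained in $S$. We conclude:
\begin{itemize}
\item[$(*)$] $S'$ contains an end of $S$ together with the next vertex of $W$ beyond that
end, and $A\cap A'$ lies within distance $2p$ of that end.
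\end{itemize}

Call a vertex of $A$ \emph{special} if it is within distance $2p$ of an end of $S$.
By $(*)$, a vertex on two chosen axes is special on both. A vertex of $A$ that is not
special lies on no other chosen axis, and its only neighbours in $T'$ are its two
neighbours on $A$. By the choice of $Q$, no two special vertices of $A$ are at a distance
divisible by $Q$.

It follows that each class of identified vertices contains at most one special vertex.
More precisely, each class has a member $z$ such that every other member $y$ is a
non-special translate of $z$ along a chosen axis through $z$. If $y\cdot s$ is defined in
$T'$, then it lies on that axis. Since $Q$ is a multiple of the period, $z\cdot s$ is then
defined and is identified with $y\cdot s$. So the identification is a congruence, and
$\Gamma$ is folded. Each chosen axis becomes a cycle of length $Q$, so $\Gamma$ is finite.
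Each of $z_0$ and $z_L$ is either special or on no chosen axis. Thus they are not
identified with each other.

For (i), note that every subpath of $W$ of length $\rho+60p\le r$ contains a probe, and so
meets a site. Hence all components of $W$ outside the sites have length less than $r$.
Their vertices lie on no chosen axis, so they are not identified with anything, and those
on links have degree two. Each link lies between two sites, so there are at most $m$ links.
The remaining vertices of $\Gamma$ lie on at most $m$ cycles of length $O(p\log L)$, on at
most $m$ plain sites, on at most $m$ components of length less than $2p$, or on the
components containing $z_0$ and $z_L$. This proves (i).

For the other parts, observe that $b$ is an end of a site $S$, because $b$ lies in a site
and $a$ lies in none. Suppose first that $S=A\cap W$ for a chosen axis $A$. By $(*)$, any
other chosen axis meets $A$ only within distance $2p$ of the other end $b'$ of $S$. On the
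cycle formed by $A$, which has length greater than $20p$, the vertices $b$ and $b'$ are at
distance at least $10p$. The collar is therefore the segment of this cycle of radius $4p$
about $b$, and only $b$ has a neighbour off the cycle. It meets no other cycle, no link and
no collar about $b'$. It contains neither $z_0$ nor $z_L$, since either of these can lie on
the cycle only as $b'$. A walk as in (iv) lifts to a path in $T$ that starts with $a,b$ and
then makes $3p$ steps along $A$, in one of the two directions. If this path were periodic,
it would lie on $A$ by Lemma~\ref{lem:axis}(i). Then $a\in A\cap W=S$, a contradiction.

Suppose now that $S$ is plain; by symmetry, let $b$ be its first vertex. We claim that no
chosen axis contains any of the first $4p+1$ vertices of $S$. The site of such an axis does
not contain $a$, so it would begin at one of these vertices. As $b$ lies in the first third
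of the probe of $S$, that probe would contain a periodic subpath of length $20p$. This
proves the claim. Hence the collar consists of the first $4p+1$ vertices of $S$, all of
degree two and on none of the cycles. Plain sites are pairwise disjoint and have length at
least $20p$, so (ii) and (iii) follow. Part (iv) holds because the first $3p$ arcs of $S$
form a path that is not periodic.
\end{proof}


\section{Laws have superlinear length}
\label{sec:main}

We now put the links of $\Gamma$ into a common template. Two short lemmas will show that
this can be done without losing the property of separating $w$.

Let $w,p,r,m$ and $\Gamma$ be as in Section~\ref{sec:periodic}, and put $\lambda=4p+1$.
Given a template $Y$, attach an infinite branch of the Cayley tree at each free slot. This
gives a folded digraph $\widehat Y$ with no free slots. The \emph{depth} of a vertex of
$\widehat Y$ is its distance from $Y$. If $\xi$ is a reduced word of length $k\ge 1$ whose
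first letter gives a free slot of $Y$ at $y$, then $y\cdot\xi$ has depth $k$, and it
determines both $y$ and $\xi$.

\paragraph{Construction 3}
Let $a_0a_1\cdots a_\ell$ be a link, and take a $p$-passage of its label in $Y$, from
$(y,i)$ to $(y',j-1)$. An \emph{outward walk} is a non-backtracking walk of length
$\lambda$ in $\Gamma$ that begins with $a_i,a_{i-1}$ or with $a_{j-1},a_j$. It makes between
$1$ and $p$ steps to an end of the link, and then between $3p+1$ and $4p$ steps in the
collar. By Proposition~\ref{prop:skeleton}(ii), there are at most two outward walks at each
end. Their last vertices are the \emph{ports}.

Let $R$ consist of $a_i,\dots,a_{j-1}$ and the vertices of the outward walks. The set $R$
induces a tree in $\Gamma$, and a vertex of $R$ that is not a port has all its neighbours
in $R$. Let $\varphi:R\to V(\widehat Y)$ be the unique map with $\varphi(a_i)=y$ that
preserves the arcs of this tree and their labels.

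\bigskip

The map $\varphi$ sends $a_i,\dots,a_{j-1}$ into $Y$, and it sends the outward walks through
the two free slots of the passage. So the ports go to depth $\lambda$, and all other
vertices of $R$ go to smaller depths. Distinct ports have distinct images. Indeed, two
outward walks at the same end have different labels, and walks at different ends leave $Y$
through different slots.

\begin{lemma}\label{lem:ports}
For a given link, each vertex of $\widehat Y$ is the image of a port for at most four
$p$-passages.
\end{lemma}

\begin{proof}
A vertex $\zeta$ of depth $\lambda$ determines a vertex of $Y$ and the reduced word $\xi$
of length $\lambda$ that leads from it to $\zeta$. If $\zeta$ is the image of a port, then
$\xi$ is the label of the corresponding outward walk. Fix an end of the link and one of the
at most two directions in its collar. It suffices to show that at most one passage reaches
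$\zeta$ in this way. By symmetry, we take the end $a_0$.

Suppose that the outward walks from $a_i$ and $a_{i'}$ in the fixed direction both have
label $\xi$, where $1\le i'<i\le p$. The second walk is the first one shifted by $i-i'$
steps, so $\xi$ has period $i-i'<p$. But these walks contain a walk of length $3p+1$ from
$a_0$ into the collar, contrary to Proposition~\ref{prop:skeleton}(iv). Thus $\zeta$
determines $i$ as well as $y$, and $(y,i)$ determines the passage.
\end{proof}

\begin{lemma}\label{lem:glue}
Suppose that the label of every link has at least $16m$ $p$-passages in $Y$. Then $w$ is
separated by a folded digraph with at most $|V(Y)|+O(mp\log L+r)$ vertices.
\end{lemma}

\begin{proof}
Choose a passage for each link in turn, so that no two ports have the same image. This is
possible: the earlier links have fewer than $4m$ ports in total, and by
Lemma~\ref{lem:ports} each of them rules out at most four passages.

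By Proposition~\ref{prop:skeleton}(iii), the sets $R$ of different links are disjoint, and
they avoid $z_0$ and $z_L$. So the maps of Construction~3 combine into a single partial
map $\varphi$ from $V(\Gamma)$ to $V(\widehat Y)$. Identify two vertices of $\Gamma$ if they
have the same image under $\varphi$. Vertices outside the domain of $\varphi$ are not
identified with anything.

This is a congruence. To see it, let $u\ne u'$ and $\varphi(u)=\varphi(u')$. Neither
vertex is a port, since only ports go to depth $\lambda$, and their images are distinct.
If $u\cdot s$ and $u'\cdot s$ are both defined in $\Gamma$, they therefore lie in the
domain of $\varphi$, and
$$
  \varphi(u\cdot s)=\varphi(u)\cdot s=\varphi(u')\cdot s=\varphi(u'\cdot s).
$$
Hence the quotient is folded. The vertices $z_0$ and $z_L$ remain distinct, so the quotient
separates $w$.

All but at most $2p$ vertices of each link are mapped into $Y$. The bound on the number of
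vertices now follows from Proposition~\ref{prop:skeleton}(i).
\end{proof}

We are ready to answer Question~\ref{q:linear}.

\begin{theorem}\label{thm:main}
There are constants $C,c>0$ such that every reduced word of length $L\ge2$ is separated by
a folded digraph with at most $CL^{9/11}\log L$ vertices. Consequently
$D(L)=O(L^{9/11}\log L)$, and for all $n\ge2$,
$$
  \alpha(n)\ge c\,(n/\log n)^{11/9}.
$$
\end{theorem}

\begin{proof}
A reduced word of length $L$ is separated by a path with $L+1$ vertices, so we may assume
that $L$ is large. Put
$$
  r=\lceil L^{6/11}\rceil,\qquad
  p=\lceil L^{4/11}\rceil,\qquad
  N=\lceil KL^{9/11}\rceil,
$$
where $K=\max\{3C_0,4096\}$ and $C_0$ is the constant of Theorem~\ref{thm:template}. Then
$200p\le r\le L$, so Construction~2 applies, with $m=\lfloor4L/r\rfloor\le4L^{5/11}$. Since
$r\le2L^{6/11}$, we have $N\ge C_0r^{3/2}$, $Np\ge r^2$, and
$$
  \frac{Np^2}{16r^2}\ge\frac{K}{64}\,L^{5/11}\ge16m .
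$$
Apply Theorem~\ref{thm:template}, with $N$ in place of $n$, to the labels of the links.
It gives a template with $O(L^{9/11}\log L)$ vertices in which each label has at least
$16m$ $p$-passages. As $mp=O(L^{9/11})$, Lemma~\ref{lem:glue} yields a separating digraph
with $O(L^{9/11}\log L)$ vertices. This proves the first assertion and the bound on $D(L)$.

Now let $L$ be the length of a law of $S_n$, where $n\ge2$. Then $L\ge2$ and
$n<CL^{9/11}\log L$. If $L\le n^2$, this gives $L>(n/(2C\log n))^{11/9}$. If $L>n^2$, the
required bound is immediate.
\end{proof}

\paragraph{Remark:}
We have no reason to believe that the exponent $11/9$ is best possible. If the term
$r^{3/2}$ in Lemma~\ref{lem:walk} could be replaced by $r^{\theta}$ with
$4/3\le\theta<3/2$, the same proof would give the exponent $1+1/(3\theta)$. We do not know
whether $\alpha(n)$ is bounded by a polynomial in $n$. Note also that the separating
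permutations depend on the word, so Theorem~\ref{thm:main} gives no bound on the girth of
any one Cayley graph of $S_n$.

\end{document}
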